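# Tractability of the Quantified Constraint Satisfaction Problem is Undecidable on Four Elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Quantified Constraint Satisfaction Problem (QCSP) asks whether a fully quantified conjunction of relations from a fixed constraint language is true. Its complexity has been classified on two elements and, in the presence of constants, on three. We show that on four elements no effective classification exists unless P = NP. From a two-counter machine we compute a relation on a 4-element domain whose QCSP is coNP-complete if the machine halts and is in P otherwise. We also build infinitely many languages on the same domain whose QCSPs, under the Exponential Time Hypothesis, are pairwise inequivalent and lie strictly between P and coNP-complete.

## 1 Introduction

Let $A$ be a finite set and $\Gamma$ a finite set of relations on $A$, called a *constraint language*. An instance of $\mathrm{QCSP}(\Gamma)$ is a sentence $Q_1x_1\dots Q_nx_n\,\Phi$, where each $Q_i$ is $\forall$ or $\exists$ and $\Phi$ is a conjunction of relations from $\Gamma$. The task is to decide whether the sentence is true. Allowing only $\exists$ gives the Constraint Satisfaction Problem $\mathrm{CSP}(\Gamma)$. Bulatov [2] and Zhuk [11] proved that $\mathrm{CSP}(\Gamma)$ is always in P or NP-complete, and their criterion can be checked by an algorithm. The central problem about the QCSP has been to find a classification of the same kind.

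### 1.1 Complexity of the QCSP

Such classifications exist for the smallest domains.

**Theorem 1** ([10, 3]). *If $|A|=2$, then $\mathrm{QCSP}(\Gamma)$ is in P or PSpace-complete.*

**Theorem 2** (Zhuk and Martin [13]). *If $|A|=3$ and $\Gamma$ contains the constant relations $x=a$ for all $a\in A$, then $\mathrm{QCSP}(\Gamma)$ is in P, NP-complete, coNP-complete, or PSpace-complete.*

Both theorems come with explicit criteria. Zhuk and Martin also found a DP-complete language on 4 elements and a $\Theta_2^P$-complete language on 10 elements. The strongest general result is the following.

**Theorem 3** (Zhuk [12]). *For every $\Gamma$ on a finite set, $\mathrm{QCSP}(\Gamma)$ is in $\Pi_2^P$ or PSpace-complete. For some $\Gamma$ on 6 elements it is $\Pi_2^P$-complete.*

This gives seven complexity classes. Zhuk asks whether there are any others [12, Question 4] and suggests that there may be none. In particular, he asks whether every QCSP is in P, NP-hard, or coNP-hard [12, Question 5].

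### 1.2 The next domain size

Even if the general picture were complicated, one could hope to proceed one domain size at a time. After Theorems 1 and 2, the natural questions are these.

**Question 1.** Is there an algorithm that decides, for $\Gamma$ on four elements, whether $\mathrm{QCSP}(\Gamma)$ is in P?

**Question 2.** Do only finitely many complexities occur on four elements?

A small domain leaves little room for unusual behaviour. On a large domain one can reserve separate elements for states, types and data. On four elements they must share values, and an instance may connect any coordinate of one relation to any coordinate of another. Once a language can express a few Boolean gates, it is difficult to stop an instance from composing them into an arbitrary circuit.

We show that both questions nevertheless have negative answers, under standard assumptions. The closest earlier result that we know concerns circuits over a fixed finite algebra. Idziak, Kawałek and Krzaczkowski [5] found problems of intermediate complexity there, assuming the Exponential Time Hypothesis and a conjectured lower bound for modular circuits. In our setting the required size lower bounds are proved unconditionally.

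## 2 Main Results

### 2.1 Undecidability

**Theorem 4.** *There is an algorithm that, given a two-counter machine $\mathcal P$, outputs a relation $R$ on a 4-element set such that*

- *$\mathrm{QCSP}(\{R\})$ is coNP-complete if $\mathcal P$ halts when started with empty counters;*
- *$\mathrm{QCSP}(\{R\})$ is in P otherwise.*

This halting problem is undecidable [9]. Hence, unless P = NP, neither tractability nor coNP-hardness of the QCSP is decidable on four elements. In particular, no decidable condition on polymorphisms describes the tractable languages. The arity of $R$ grows with $\mathcal P$, as it must, since there are only finitely many relations of each arity.

### 2.2 What lies between P and coNP?

We use classes of limited nondeterminism, in the spirit of [7]. Let $\mathrm{coNP}[f]$ consist of the problems whose No-instances of length $n$ are exactly the inputs with a witness of length $O(f(n))$, checkable in polynomial time. Completeness refers to polynomial-time many-one reductions. Put $\lambda(n)=\log n/\log\log n$.

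**Theorem 5.** *For every $k\ge2$ there is a language $\Gamma_k$ on four elements such that $\mathrm{QCSP}(\Gamma_k)$ is complete for $\mathrm{coNP}[\lambda^k]$.*

The Exponential Time Hypothesis (ETH) [6] implies that 3-SAT with $D$ variables cannot be solved in time $2^{o(D)}$.

**Corollary 6.** *Assume ETH. Then the problems $\mathrm{QCSP}(\Gamma_2),\mathrm{QCSP}(\Gamma_3),\dots$ form a strictly increasing chain under polynomial-time Turing reductions. None of them is in P, NP-hard, or coNP-hard.*

These problems are solvable in quasipolynomial time. A different intermediate class comes from a small language that can be written down completely.

**Theorem 7.** *There is a language on four elements, with seven relations of arity at most 7, whose QCSP is complete for $\bigcup_c\mathrm{coNP}[2^{c\sqrt{\log n}}]$.*

### 2.3 PSpace-complete languages

Zhuk characterizes PSpace-completeness by the definability of certain *mighty tuples* of relations. He conjectures that one kind, the mighty tuple II, suffices [12, Conjecture 1]. This also fails on four elements, by a short independent argument.

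**Theorem 8.** *There is a language on four elements whose QCSP is PSpace-complete and which q-defines no mighty tuple II.*

### 2.4 Idea of the proof

View a sentence as a game between the Universal Player (UP) and the Existential Player (EP). Our relations are gates that check a condition on their inputs and compute an output. The EP has no real choices, so a sentence is a circuit, and the UP looks for an input on which some check fails.

One universal variable acts as a switch. Depending on its value, a wire shows either a set of variables, its *scope*, or a Boolean function, its *value*. The gates that perform general Boolean computation work only on a scope that has been *certified*. Suppose that certifying $d$ variables takes about $p(d)$ gates. Then the QCSP is equivalent to unsatisfiability of circuits with $d$ inputs padded to size $p(d)$. The main work is to control $p$.

A certificate must add variables to the scope one at a time, and each step requires auxiliary wires. Their values are graphs whose vertices are universal variables, and these graphs encode configurations of a counter machine. The memory is thus stored in the variables of the instance, which is why the domain does not grow. An instance may identify variables or replace them by constants, so two things have to be forced: that a genuine configuration appears at all, and that it is then read correctly. Replacing a variable by a constant also destroys a token, so the machine is necessarily lossy.

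Gates that are switched off by a wildcard element appear in the coNP-complete language of [13] and the $\Pi_2^P$-complete language of [12]. Using a universal variable in place of a missing constant also follows [12]. The simulation of a two-counter machine on a growing budget of tokens is the standard argument for reset nets and lossy counter machines [4, 8]. We give it in full because we need growth rates.

### 2.5 What remains open

Our languages do not contain constant relations, and the proof depends on this. We also do not show that three elements are too few when constants are absent. Finally, Corollary 6 uses ETH, and we do not know whether P ≠ NP suffices.

**Question 3.** Is tractability decidable for languages on four elements that contain all constant relations?

### 2.6 Structure of the paper

Section 3 defines the gates and reduces the complexity of the QCSP to the size of certificates. Section 4 proves Theorem 7. Section 5 derives Theorems 4 and 5 and Corollary 6 from a simulation theorem, which is proved in Section 6. Section 7 proves Theorem 8.

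## 3 Circuit languages

### 3.1 Gates

Until Section 7 the domain is $A=\{0,1,2,*\}$. Put $\mu(2)=1$ and $\mu(0)=\mu(1)=0$. A variable with value 2 is called *marked*. We write $[m]=\{1,\dots,m\}$.

A *gate* has a *control input* $z$, *mark inputs* $x_1,\dots,x_m$, *wire inputs* $y_1,\dots,y_l$, and an *output* $y$. For each of the cases $z=0$ and $z=2$, it has a *condition* and an *output function*. Both are Boolean functions of $m+l$ arguments.

We identify a gate with the following relation on $A$. Every tuple in which some input equals $*$ belongs to the relation. Any other tuple belongs to it if and only if all its wire inputs lie in $\{0,1\}$ and one of the following holds:

- $z=1$, and all wire inputs and the output equal 1;
- $z\in\{0,2\}$, the tuple $(\mu(x_1),\dots,\mu(x_m),y_1,\dots,y_l)$ satisfies the condition for $z$, and $y$ is the value of the output function for $z$ on this tuple.

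When describing gates we write $x$ for $\mu(x)$, and we write conjunction as a product. There are six *basic gates*.

| Gate | Mark inputs | Wire inputs | Condition, $z=0$ | Output, $z=0$ | Condition, $z=2$ | Output, $z=2$ |
|---|---|---|---|---|---|---|
| Zero | none | none | none | $0$ | none | $0$ |
| Edge | $u,v$ | $c$ | $c=0$ | $c$ | none | $c\vee uv$ |
| Pos | $x$ | $a$ | $x\le a$ | $a$ | $a=0$ | $x$ |
| Neg | $x$ | $a$ | $x\le a$ | $a$ | $a=0$ | $\neg x$ |
| And | none | $a,b,b',c,c'$ | all equal | $a$ | $a=0,\ b\ne b',\ c\ne c'$ | $bc$ |
| Nand | none | $a,b,b',c,c'$ | all equal | $a$ | $a=0,\ b\ne b',\ c\ne c'$ | $\neg(bc)$ |

A *rule* is a gate with a distinguished mark input $x$ and a distinguished wire input $p$, whose output is $p\vee x$ for $z=0$ and $p$ for $z=2$. Its other inputs and its conditions are arbitrary.

A *circuit language* consists of the basic gates and finitely many rules. For the rest of this section, $\Gamma$ is a circuit language.

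### 3.2 Evaluating a sentence

Fix an instance of $\mathrm{QCSP}(\Gamma)$, and let $U$ be its set of universal variables. Call these variables *defined*. As long as possible, take the first constraint whose inputs are all defined and whose output is not. Declare its output defined, call it a *wire*, and call the constraint its *definition*. This process orders the wires. A constraint is *active* if all its inputs are defined when the process ends.

An *assignment* is a map $\alpha\colon U\to\{0,1,2\}$. Extend it to the wires in order: $\alpha(y)$ is the unique value that satisfies the definition of $y$, or 0 if there is none. Wires therefore take values in $\{0,1\}$. For a wire $y$, let $\alpha^y$ be the assignment obtained from $\alpha$ by resetting to 0 all universal variables quantified after $y$.

**Lemma 9.** *The instance is true if and only if, for every assignment $\alpha$,*

*(a) every active constraint holds under $\alpha$, and*

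*(b) $\alpha(y)=\alpha^y(y)$ for every wire $y$.*

*Proof.* Suppose the EP has a winning strategy and the UP plays $\alpha$. By induction on the wires, the EP must give each wire $y$ the value $\alpha(y)$. This proves (a). Her move at $y$ is the same against $\alpha$ and $\alpha^y$, which proves (b).

Conversely, assume (a) and (b). By (a), the output of an active constraint is never a universal variable, since such a variable can take the value 2. Hence the output is a wire.

Let $\alpha$ be the play of the UP with every $*$ replaced by 0. The EP plays $*$ on undefined variables. On a wire $y$ she plays $\alpha^y(y)$, which depends only on earlier moves and equals $\alpha(y)$ by (b). Every constraint with an input equal to $*$ holds. Every other constraint is active and has the same values as under $\alpha$, so it holds by (a). ∎

### 3.3 What a wire can compute

A wire is *correct* if its definition and the definitions of all earlier wires hold under every assignment.

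Inside Boolean functions, a variable $v\in U$ stands for $\mu(\alpha(v))$. A *2-DNF* is a disjunction of products of at most two variables, without negations. The constants 0 and 1 are 2-DNFs. For a set $V$ of variables, $\bigvee V$ is their disjunction.

We say that a wire $y$ has *control* $z\in U$, *scope* $V\subseteq U\setminus\{z\}$ and *value* $f$ if $f$ is a Boolean function of $U\setminus\{z\}$ and, for every assignment $\alpha$,

$$
\alpha(y)=\begin{cases}\bigvee V&\text{if }\alpha(z)=0,\\ 1&\text{if }\alpha(z)=1,\\ f&\text{if }\alpha(z)=2.\end{cases}
$$

Let $\varepsilon_v$ be the assignment that sends $v$ to 1 and all other variables to 0. Then $z$ is the only variable with $\varepsilon_z(y)=1$. So the control, scope and value are unique. A set is *certified* if it is the scope of a correct wire with value 0.

**Lemma 10.** *Every correct wire $y$ has a control $z$, a scope $V$ and a value $f$. Moreover, $f=h\vee G$, where $G$ is a 2-DNF and $h$ either is 0 or depends only on the variables of a certified set $S\subseteq V$. One of the following holds:*

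*(i) the definition of $y$ has control input $z$, and all its wire inputs are wires with control $z$;*

*(ii) for an earlier wire $y'$ with control $z$, either $y=y'$ under all assignments, or there is $x\in U$ such that $y=y'\vee\mu(x)$ under all assignments.*

We will use two consequences of the form of $f$. A wire with empty scope has a 2-DNF as its value. The value of any wire is monotone in each variable outside its scope.

*Proof.* We use induction on the wires. A wire input of the definition of $y$ cannot be a universal variable, since it never takes the value 2. So it is an earlier wire. Consider two cases.

**Case 1.** The control input is a universal variable $z$. Under $\varepsilon_z$ all wire inputs must equal 1, so they have control $z$. This gives (i). Each mark input is of one of three kinds:

- a variable from $U\setminus\{z\}$;
- a wire, which acts as the constant 0;
- the variable $z$, which acts as 0 when $z=0$ and as 1 when $z=2$.

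For Zero there is nothing to prove. For Edge, the input $c$ has empty scope. So $y$ has empty scope and its value is a 2-DNF. For a rule, $y$ has the value of $p$, and its scope is that of $p$, together with $x$ if $x\in U\setminus\{z\}$.

For the other four gates, $y$ has the same scope $V$ as $a$, and $a$ has value 0. Thus $V$ is certified, and it suffices to show that $f$ depends only on $V$. For Pos and Neg, the condition $x\le a$ shows that $x$ belongs to $V$ or acts as a constant. For And and Nand, the wires $b$ and $b'$ have scope $V$ and complementary values. Both values are monotone in every variable outside $V$, so neither depends on such a variable. The same holds for $c$ and $c'$.

**Case 2.** The control input is a wire $w$, with control $z$. Then the gate only sees the control values 0 and 1. For Zero we get $y=w$.

Otherwise, let $y'$ be the input $c$ of Edge, the input $p$ of a rule, or the input $a$ of any other gate. We have $y'=1$ whenever $w=1$, so $y'$ has control $z$. For a basic gate $y=y'$, and for a rule $y=y'\vee\mu(x)$. In the latter case:

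- if $x$ is a wire, then $y=y'$;
- if $x=z$, then $y$ has the scope of $y'$ and value 1;
- otherwise, $x$ is added to the scope and as a disjunct to the value.

In each case (ii) holds and the value has the required form. ∎

### 3.4 Certificates determine the complexity

**Lemma 11.** *Suppose $f(n)\ge\log n$, and all certified sets in instances of length $n$ have size $O(f(n))$. Then $\mathrm{QCSP}(\Gamma)\in\mathrm{coNP}[f]$. In particular, $\mathrm{QCSP}(\Gamma)$ is always in coNP, and it is in P if we can take $f(n)=\log n$.*

*Proof.* Consider a No-instance. If some wire is incorrect, choose an assignment $\alpha$ that violates the definition of the first incorrect wire. Otherwise, choose $\alpha$ violating (a) or (b) of Lemma 9. In either case, the violation is determined by the values of boundedly many universal variables and correct wires, under $\alpha$ and possibly under one assignment $\alpha^y$.

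Let $K$ contain these universal variables. For each of the wires involved, with value $h\vee G$ as in Lemma 10, add to $K$:

- its control and the certified set on which $h$ depends, if $h\neq0$;
- for each of the at most two assignments, one marked variable of its scope, if there is one;
- for each of these assignments, the variables of one true product of $G$, if there is one.

Reset all variables outside $K$ to 0. Since $\bigvee V$ and $G$ are monotone, none of the values involved changes. So the violation remains.

The set $K$ is a union of boundedly many certified sets and boundedly many further variables. A certified set can be specified by naming a wire. Indeed, mark each variable in turn, with all others equal to 0, and record when the wire equals 1. This finds its scope, possibly together with its control. Hence the new assignment has a description of length $O(f(n))$.

The verifier decodes an assignment and checks in polynomial time that it violates (a) or (b). By Lemma 9, it never accepts a Yes-instance. ∎

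A *certificate for $D$ variables* is a true sentence $\forall z\,\forall v_1\dots\forall v_D\,\exists\bar y\ \Phi$ in which some wire has control $z$, scope $\{v_1,\dots,v_D\}$ and value 0.

We build such sentences by adding gates one at a time, each with control input $z$ and a fresh existential output. By Lemma 9, the sentence stays true as long as the inputs satisfy the conditions for $z=0$ and $z=2$. To set a mark input to the constant 0, we use the output of Zero. With Zero and Edge we can build a wire with empty scope for any 2-DNF in $v_1,\dots,v_D$ other than 1, using $O(D^2)$ gates.

**Lemma 12.** *Given a certificate for $D\ge1$ variables and a Boolean circuit $C$ with $D$ inputs, one can construct in polynomial time an instance of $\mathrm{QCSP}(\Gamma)$ that is true if and only if $C$ is unsatisfiable.*

*Proof.* Let $a$ be the wire with scope $\{v_1,\dots,v_D\}$ and value 0. Assume that $C$ uses conjunction and negation. Represent each node of $C$ by two wires with the scope of $a$, whose values are the function computed at the node and its complement. For inputs use Pos and Neg, for conjunctions use And and Nand, and for negations swap the two wires. All conditions hold.

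Finally, add a Pos gate with mark input $v_1$ whose wire input computes the output of $C$. Its condition for $z=0$ holds. Its condition for $z=2$ holds under all assignments exactly when $C$ is unsatisfiable. ∎

### 3.5 Positions

For lower bounds, fix an instance and a variable $z\in U$. A pair $(V,F)$ is a *position* if

- $F$ is a 2-DNF other than the constant 1;
- $F$ does not depend on any variable of $V$;
- some correct wire with control $z$ has scope $V$ and value $F$.

We say that such a wire *realizes* the position. A certified set $S$ gives a position $(S,0)$ for a suitable $z$. The number of positions is at most the number of wires.

**Lemma 13.** *Let $(V,F)$ be a position with $V\ne\varnothing$. The first wire realizing it is defined by a rule with control input $z$. The input $x$ of this rule belongs to $V$, and the input $p$ realizes $(V\setminus\{x\},F)$.*

*Proof.* Let $y$ be this wire. Suppose case (ii) of Lemma 10 holds. Since $y$ is first, it does not coincide with an earlier wire, so $y=y'\vee\mu(x)$. If $x=z$, then $F=1$. Otherwise $x\in V$ and $x\le F$, and since $F$ does not depend on $x$, again $F=1$. So case (i) holds.

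Zero and Edge produce empty scopes. The other basic gates produce values depending only on $V$. That would force $F=0$, and their input $a$ would be an earlier wire realizing $(V,F)$.

Thus $y$ is defined by a rule and has the same value as $p$. Since $y$ is first, its scope is larger than that of $p$. The claim follows. ∎

We call this constraint *the rule at* $(V,F)$.

## 4 A concrete intermediate language

Let $\Gamma$ consist of the six basic gates and one rule with mark input $x$ and wire inputs $p,q_1,q_2$. Its conditions are

$$
q_1\vee q_2=p\quad\text{for }z=0,\qquad\qquad q_1=q_2=p\vee x\quad\text{for }z=2.
$$

Thus, to add $x$ to a scope $V$, one must cover $V$ by two sets and build both with $x$ added to the value.

**Lemma 14.** *A certificate for $D$ variables can be constructed in time $2^{O(\log^2D)}$.*

*Proof.* We recursively build a wire with scope $V$ and value $\bigvee T$, for any $V,T\subseteq\{v_1,\dots,v_D\}$. If $V=\varnothing$, we use Zero and Edge. Otherwise, choose $x\in V$, split $V\setminus\{x\}$ into two halves, and apply the rule.

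Let $N(m)$ be the largest number of gates used when $|V|\le m$. Then $N(0)\le D+1$ and $N(m)\le N(m-1)+2N(\lfloor m/2\rfloor)+1$. Hence $N(m)\le4m\,N(\lfloor m/2\rfloor)$, which gives the bound. ∎

**Lemma 15.** *If $(V,\bigvee T)$ is a position and $|V|\ge4^j$, then at least $2^{j^2}$ sets $T'$ with $T\subseteq T'\subseteq T\cup V$ occur in positions of the form $(V',\bigvee T')$.*

*Proof.* The case $j=0$ is trivial. For $j>0$, apply Lemma 13 repeatedly, $m=2^{2j-1}$ times. We obtain variables $x_1,\dots,x_m$ and positions $(V_i,\bigvee T)$, where $V_i=V\setminus\{x_1,\dots,x_i\}$.

At step $i$, the inputs $q_1$ and $q_2$ have value $\bigvee T\vee x_i$, and the union of their scopes is $V_i$. One of these scopes has size at least $4^{j-1}$. Induction gives $2^{(j-1)^2}$ sets $T'$ that contain $x_i$ and none of $x_1,\dots,x_{i-1}$. Different $i$ give different sets, and $2^{2j-1}\cdot2^{(j-1)^2}=2^{j^2}$. ∎

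*Proof of Theorem 7.* By Lemma 15, certified sets have size $2^{O(\sqrt{\log n})}$, so membership follows from Lemma 11.

For a problem in the class, the verifier on an input of length $n$ is a polynomial-size circuit with $D=2^{O(\sqrt{\log n})}$ inputs. By Lemma 14, a certificate for $D$ variables can be constructed in time $n^{O(1)}$. Lemma 12 completes the reduction. ∎

## 5 Proof of the main results

### 5.1 Token machines

A *token machine* has states $1,\dots,q$, an initial state $s_0$, and $r\ge1$ counters that hold tokens. A *configuration* consists of a state and the number of tokens in each counter. Each transition leads from a state to a state and performs one operation:

- $\mathrm{add}(i)$ puts a new token in counter $i$;
- $\mathrm{tick}$ leaves the counters unchanged;
- $\mathrm{move}(i,j)$, for $i\ne j$, is enabled if counter $i$ is nonempty, and moves one token from $i$ to $j$;
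- $\mathrm{zero}(i)$ is enabled if counter $i$ is empty, and leaves the counters unchanged.

The first two operations are *paid* and the last two are *free*. We require that no configuration starts an infinite sequence of free transitions.

A *run* starts in $s_0$ with empty counters. In a *lossy run*, a token may also disappear at any moment. The *cost* of a run is its number of paid transitions.

The following theorem is proved in Section 6.

**Theorem 16.** *From a token machine $M$ one can compute a circuit language $\Gamma_M$ with the following properties.*

1. *If $D\ge2$ and lossy runs of cost at most $D$ never hold more than $g$ tokens, then a certificate for $D$ variables can be constructed in time $D^{O(g+1)}$. The implied constant depends only on $M$.*
2. *Suppose $M$ has a run without losses that has cost $m$ and contains $\tau\ge1$ additions. If $L\ge1$ is an integer and $d\ge2(m+\tau L)$, then every instance with a certified set of size $d$ has at least $\min(2^{\lfloor d/2\rfloor},L^\tau)$ wires.*

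### 5.2 Proof of Theorem 4

The instructions of $\mathcal P$ are increments, zero tests with a decrement in the nonzero branch, and halt. We build a token machine $M$ with four counters. Counter 1 is a pool, counter 2 holds used tokens, and counters 3 and 4 are those of $\mathcal P$.

The machine works in rounds. In each round it simulates $\mathcal P$ from the beginning:

- before each instruction other than halt, it moves a token from the pool to counter 2;
- an increment takes a token from the pool;
- a decrement sends a token to counter 2;
- if $\mathcal P$ halts, then $M$ stops.

If $M$ needs a token and the pool is empty, it ends the round. It moves tokens from counters 2, 3 and 4 to the pool until each of them passes a zero test. It then performs $\mathrm{add}(1)$ and starts the next round.

Each simulated instruction uses a token from the pool, so there is no infinite sequence of free transitions. Even in a lossy run, each round starts with all tokens in the pool.

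**Case 1.** $\mathcal P$ does not halt. Then the run without losses has infinitely many rounds, and its only paid transitions are additions. For $d\ge6$, apply Theorem 16(2) with $m=\tau=\lfloor d/6\rfloor$ and $L=2$. A certified set of size $d$ requires at least $2^{\lfloor d/6\rfloor}$ wires. By Lemma 11, $\mathrm{QCSP}(\Gamma_M)$ is in P.

**Case 2.** $\mathcal P$ halts after $T$ instructions. We claim that no lossy run holds more than $2T$ tokens. Consider the first addition made when $2T$ tokens are present. Its round began with at most $2T$ tokens, so it began with exactly $2T$ and lost none. That round is an exact simulation with enough tokens to reach halt, a contradiction.

By Theorem 16(1), certificates can be constructed in polynomial time. By Lemmas 11 and 12, $\mathrm{QCSP}(\Gamma_M)$ is coNP-complete.

Finally, let $R$ be the direct product of the relations of $\Gamma_M$. A constraint over $R$ splits into constraints over $\Gamma_M$. Conversely, since all factors are nonempty, a constraint over $\Gamma_M$ can be completed to one over $R$ using fresh existential variables. So the two problems are equivalent. ∎

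### 5.3 Proof of Theorem 5 and Corollary 6

We use $k$ counters. Let the procedure $P_1$ be a single tick. For $j\ge2$, let $P_j$ consist of two loops:

1. while counter $j$ is nonempty, perform $\mathrm{move}(j,j-1)$ and then $P_{j-1}$;
2. while counter $j-1$ is nonempty, perform $\mathrm{move}(j-1,j)$.

The machine $M_k$ repeats rounds consisting of $P_k$ followed by $\mathrm{add}(k)$. Put $\Gamma_k=\Gamma_{M_k}$.

The procedure $P_j$ does not touch counters above $j$. By induction, it terminates from every configuration, so $M_k$ is a token machine. If the counters below $j$ are initially empty, then $P_j$ leaves them empty, even in a lossy run. If in addition $j\ge2$, counter $j$ holds $i$ tokens and none is lost, then $P_j$ makes $\binom{i+j-2}{j-1}$ ticks. Hence the run without losses reaches $\tau$ tokens at cost

$$
m(\tau)=\sum_{i<\tau}\left(\binom{i+k-2}{k-1}+1\right)=\Theta(\tau^k).
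$$

A lossy run is no faster. When it first reaches $i+1$ tokens, it has just completed a round with $i$ tokens and no losses. Thus lossy runs of cost at most $D$ hold $O(D^{1/k})$ tokens.

*Hardness.* By Theorem 16(1), a certificate for $D$ variables can be constructed in time $2^{O(D^{1/k}\log D)}$. For $D=O(\lambda(n)^k)$ this is polynomial in $n$. Applying Lemma 12 to verifier circuits gives hardness for $\mathrm{coNP}[\lambda^k]$.

*Membership.* For large $d$, choose $\tau=\Theta(d^{1/k})$ with $m(\tau)\le d/4$, and put $L=\lfloor d/(4\tau)\rfloor\ge d^{1/3}$. By Theorem 16(2), an instance of length $n$ with a certified set of size $d$ satisfies
$$\log n=\Omega(d^{1/k}\log d).$$
If $d\ge\lambda(n)^k$, then $\log d=\Omega(\log\log n)$, so $d^{1/k}=O(\lambda(n))$. In either case $d=O(\lambda(n)^k)$. Lemma 11 completes the proof of Theorem 5. ∎

For Corollary 6, note that exhaustive search solves $\mathrm{QCSP}(\Gamma_k)$ in time $2^{O(\lambda(n)^k)}$. This is quasipolynomial, so under ETH the problem is neither NP-hard nor coNP-hard.

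The reduction above turns a 3-CNF with $D$ variables, in time $2^{o(D)}$, into an instance of length $n$ with $\lambda(n)^k=O(D)$. Under ETH, therefore, $\mathrm{QCSP}(\Gamma_k)$ has no algorithm running in time $2^{o(\lambda(n)^k)}$. So it is not in P, and $\mathrm{QCSP}(\Gamma_{k+1})$ has no polynomial-time Turing reduction to it. The reduction in the other direction exists by completeness. ∎

## 6 Simulating a token machine

In this section we prove Theorem 16. Fix a token machine $M$ with $q$ states and $r$ counters.

### 6.1 Pictures of configurations

We identify a graph without loops, whose vertices are variables, with the disjunction of the products $uv$ over its edges.

For each state $s$, define a graph $H_s$ on a set $[\ell]$ as a disjoint union of $r+2$ cliques:

- cliques $K_1,\dots,K_r$, the same for all $s$, with $i\in K_i$ and $|K_i|=r+1+i$;
- two cliques of sizes $2r+1+s$ and $2r+2q+2-s$.

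The number $\ell$ does not depend on $s$. The clique sizes are distinct, are at least $r+2$, and determine $s$. For $t=(t_1,\dots,t_\ell)$, put $H_s(t)=\bigvee_{ij\in H_s}t_it_j$.

A *picture* of the configuration $(s;n_1,\dots,n_r)$ is a graph

$$
H_s(t)\vee\bigvee_{i\in[r]}\bigvee_{v\in C_i}t_iv. \tag{1}
$$

Here $t_1,\dots,t_\ell$ are distinct variables, called *frame vertices*, and $C_1,\dots,C_r$ are pairwise disjoint sets of other variables with $|C_i|=n_i$. The edges $t_iv$ with $v\in C_i$ are called *pendant*.

### 6.2 The rules

The language $\Gamma_M$ has one rule for each state $s$ and each set $N\subseteq[r]$. The set $N$ is meant to list the nonempty counters. The inputs of the rule are:

- mark inputs $x$, $t_1,\dots,t_\ell$, $w_1,\dots,w_\ell$, and $u_i$ for $i\in N$;
- wire inputs $p$ and $b_i,c_i,e_i$ for $i\in N$;
- further wire inputs, called *premises*, listed below.

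Put

$$
B=\bigvee_{i\in N}(c_i\vee t_iu_i),
$$

and let $B_i$ be the same expression with the term $t_iu_i$ omitted.

| Premise | Present for | Kind | Expression |
|---|---|---|---|
| window $j$ | each $j\in[\ell]$ | paid | $H_s(t)\vee B\vee x\vee\bigvee_{j'\ne j}w_{j'}$ |
| start | always | paid | $H_{s_0}(w)$ |
| tick | each tick from $s$ to $s'$ | paid | $H_{s'}(t)\vee B$ |
| add | each $\mathrm{add}(i)$ from $s$ to $s'$ | paid | $H_{s'}(t)\vee B\vee t_ix$ |
| zero | each $\mathrm{zero}(i)$ from $s$ to $s'$ with $i\notin N$ | free | $H_{s'}(t)\vee B$ |
| move | each $\mathrm{move}(i,j)$ from $s$ to $s'$ with $i\in N$ | free | $H_{s'}(t)\vee B_i\vee t_ju_i$ |
| loss $i$ | each $i\in N$ | free | $H_s(t)\vee B_i$ |

The condition for $z=0$ says that $b_i=c_i=e_i=0$ for all $i\in N$, that every paid premise equals $p$, and that every free premise equals $p\vee x$.

The condition for $z=2$ says that every premise equals its expression, and that

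$$
p=H_s(t)\vee B\vee w_1\vee\dots\vee w_\ell,\qquad c_i=t_ib_i,\qquad e_i=xb_i\quad(i\in N). \tag{2}
$$

Three parts of the rule protect the simulation. The window and start premises force a picture to appear. The wires $e_i$ prevent a whole picture from being hidden inside one $b_i$. The loss premises force each $u_i$ to be a real token.

### 6.3 Building a certificate

We prove Theorem 16(1). A *record* is a tuple $(j,s,t,w,C_1,\dots,C_r)$ such that:

- $0\le j\le D$ and $t,w\in\{0,v_1,\dots,v_D\}^\ell$;
- $C_1,\dots,C_r$ are pairwise disjoint subsets of $\{v_{j+1},\dots,v_D\}$;
- some lossy run of cost at most $D-j$ reaches $(s;|C_1|,\dots,|C_r|)$.

The *target* of this record is a wire with scope $\{v_1,\dots,v_j\}$ whose value is the disjunction of expression (1) and $w_1,\dots,w_\ell$. Here $t$ and $w$ may contain zeros and repetitions. A certificate is obtained by building the target of the record with $j=D$, $s=s_0$, all entries of $t$ and $w$ equal to 0, and all $C_i$ empty.

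If $j=0$, we build the target from Zero and Edge. If $j>0$, we use the rule for $s$ and $N=\{i:C_i\ne\varnothing\}$, with $x=v_j$ and the given $t$ and $w$. For $i\in N$, choose $u_i\in C_i$ and put $b_i=\bigvee(C_i\setminus\{u_i\})$. Then $b_i$, $c_i=t_ib_i$ and $e_i=xb_i$ are 2-DNFs, so we can build them with empty scope.

Every other wire input is the target of a record:

- For $p$, replace $j$ by $j-1$. For a window premise, also replace the corresponding entry of $w$ by $v_j$.
- For the start premise, use $j-1$, the initial configuration and the tuple $w$ in place of $t$. The new $w$ is zero.
- For a transition or loss, update the state and the sets $C_i$, and set $w$ to zero. The token added is $v_j$, and the token moved or lost is $u_i$. Use $j-1$ for a paid premise and $j$ for a free premise.

With these inputs, both conditions of the rule hold.

The recursion terminates. Indeed, $j$ never increases, and while it stays fixed we follow only losses and free transitions. An infinite sequence of those would end in an infinite sequence of free transitions.

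There are at most $q(D+1)^{2\ell+1}(rD+1)^g$ records. We build each required target once, so the total time is $D^{O(g+1)}$. ∎

### 6.4 A picture is always read correctly

Fix an arbitrary instance of $\mathrm{QCSP}(\Gamma_M)$ and a control $z$. When considering the rule at a position, we identify its wire inputs with their values. Each mark input is then a variable or one of the constants 0 and 1.

By Lemma 13, the paid premises of the rule at $(V,F)$ have scope $V\setminus\{x\}$, and its free premises have scope $V$.

**Lemma 17.** *Let $(V,F)$ be a position, where $V\ne\varnothing$ and $F$ is a picture of a configuration $\kappa$. Let $x$ be the variable given by Lemma 13. For every transition from $\kappa$ to a configuration $\kappa'$, there is a picture $F'$ of $\kappa'$ with the following properties.*

- *The pair $(V,F')$ is a position if the transition is free, and $(V\setminus\{x\},F')$ is a position if it is paid.*
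- *The vertices of $F'$ are those of $F$, together with $x$ if the transition is an addition.*

*Proof.* Suppose the rule at $(V,F)$ is the one for $s$ and $N$. We use the names of its inputs from Section 6.2. We do not yet know that they have their intended meaning.

The wires $b_i,c_i,e_i$ have empty scope, so their values are 2-DNFs. Thus (2) writes $F$ as a disjunction of products of at most two variables. Every nonzero product implies $F$, so it is an edge of $F$. Conversely, every edge of $F$ is one of these products. In particular, all $w_j$ are 0.

**Step 1.** *Every edge contributed by $c_i\vee t_iu_i$ contains $t_i$ as a vertex.*

This is clear for $t_iu_i$. It is also clear for $c_i=t_ib_i$, unless $t_i$ is the constant 1. In that case $b_i=c_i$ is a subgraph of $F$, and $e_i=xc_i$. Since $x\in V$, it is not a vertex of $F$. If $c_i$ had an edge $uv$, then $\{x,u,v\}$ would be a minimal set of marked variables making $e_i$ true. This is impossible for a 2-DNF, so $c_i=0$.

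**Step 2.** *The inputs $t_1,\dots,t_\ell$ are exactly the frame vertices of $F$, and $s$ is the state of $\kappa$.*

Let $u$ be a frame vertex that is not among $t_1,\dots,t_r$. Its clique has at least $r+2$ vertices, so it contains another vertex $v$ not among $t_1,\dots,t_r$. By Step 1, the edge $uv$ does not come from $B$. It therefore comes from $H_s(t)$, and $u$ is some $t_j$.

Thus all $\ell$ frame vertices occur among the $\ell$ inputs $t_j$. So $j\mapsto t_j$ is a bijection onto the frame vertices. It maps each clique of $H_s$ into a clique of the frame. There are $r+2$ cliques on each side, so it maps cliques onto cliques. Comparing sizes shows that $s$ is the state of $\kappa$ and that $K_i$ is mapped onto the clique of counter $i$.

**Step 3.** *The set $N$ consists of the nonempty counters, and $u_i$ is a token of counter $i$ for each $i\in N$.*

Let $C_i$ be the set of tokens of counter $i$ in $F$. A pendant edge of this counter does not come from $H_s(t)$, so it contains $t_j$ for some $j\in N$. By Step 2, $j=i$. Hence $C_i\ne\varnothing$ implies $i\in N$, and $F$ is expression (1) with the present tuple $t$.

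Moreover, $B$ consists of all pendant edges and possibly some edges inside the images of $K_1,\dots,K_r$. The latter edges belong to $H_{s'}(t)$ for every $s'$.

Now let $i\in N$. The premise loss $i$ has scope $V$ and precedes the first wire realizing $(V,F)$. Its value $H_s(t)\vee B_i$ therefore differs from $F$. The missing edge must be $t_iu_i$, and it must be pendant. Hence $u_i\in C_i$, and $B_i$ contains exactly the other pendant edges.

By Steps 2 and 3, the rule has a premise for every transition enabled in $\kappa$. Its expression in the table is the required picture $F'$. No vertex of $F'$ lies in the scope of that premise, so the premise realizes a position. ∎

### 6.5 Counting positions

We prove Theorem 16(2). Let $S$ be a certified set of size $d$, and start from the position $(S,0)$.

At a position $(V,F)$ with $V\ne\varnothing$, Lemma 13 always lets us *skip* the variable $x$, that is, pass to $(V\setminus\{x\},F)$. We will only pass to positions whose new variables are taken from the current scope. A skipped variable therefore never appears again.

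**Finding a picture.** Consider the rule at a position $(V,\bigvee T)$ with $V\ne\varnothing$. By (2), each $w_j$ is the constant 0 or a variable from $T$. There are two cases.

- The inputs $w_1,\dots,w_\ell$ are distinct variables. Then the start premise realizes a position with scope $V\setminus\{x\}$ whose value is a picture of the initial configuration.
- Some $w_j$ is 0 or equals another $w_{j'}$. Then omitting it does not change the disjunction in (2). So the premise window $j$ realizes $(V\setminus\{x\},\bigvee T\vee x)$. We say that we *pick* $x$.

Suppose the first case never occurs at a position reached from $(S,0)$ by fewer than $\lfloor d/2\rfloor$ picks and skips. Then every sequence of $\lfloor d/2\rfloor$ picks and skips is possible. Two such sequences first differ at a variable that one picks and the other skips, so they end at different positions. This gives $2^{\lfloor d/2\rfloor}$ positions, and we are done.

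Otherwise, we obtain a position $(V_0,F_0)$, where $F_0$ is a picture of the initial configuration and $|V_0|\ge d/2\ge m+\tau L$.

**Following the run.** Starting from $(V_0,F_0)$, follow the given run of $M$ using Lemma 17. Before each of its $\tau$ additions, skip any number of variables from 0 to $L-1$. This removes at most $m+\tau(L-1)$ variables from the scope, so the scope stays nonempty throughout.

There are $L^\tau$ choices for the numbers of skips. Two different choices first diverge at a position where one adds the variable $x$ as a token and the other skips it. In the first case, $x$ remains a vertex of every later picture, because the run has no losses. In the second case, $x$ never appears. The $L^\tau$ final positions are therefore distinct.

Distinct positions are realized by distinct wires, which completes the proof of Theorem 16. ∎

## 7 Mighty tuples

We recall the definitions from [12]. A language *q-defines* a relation if the relation is definable over it using conjunction and both quantifiers. Such a relation is preserved by every surjective polymorphism of the language [1]. Here a polymorphism is an operation that preserves all the relations when applied coordinatewise.

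Let $B_{\mathbf z},C_{\mathbf z},D_{\mathbf z}$ be unary relations with a parameter $\mathbf z\in A^{|A|}$. Let $Q^\alpha_{\mathbf z}$ be a binary relation with a further parameter $\alpha\in A^m$. The parameters are regarded as additional coordinates of the relations. Write $Q_{\mathbf z}^{\forall}$ for the intersection of $Q_{\mathbf z}^\alpha$ over constant tuples $\alpha$, and $Q_{\mathbf z}^{\forall\forall}$ for the intersection over all $\alpha$. Write $B+Q$ for the image of $B$ under $Q$.

These relations form a *mighty tuple II* if $B_{\mathbf z}\cap C_{\mathbf z}=\varnothing$ for some $\mathbf z$, and the following hold for every $\mathbf z$:

1. $B_{\mathbf z}$ and $C_{\mathbf z}$ are nonempty;
2. every $Q^\alpha_{\mathbf z}$ is an equivalence relation on $D_{\mathbf z}$;
3. $B_{\mathbf z}+Q_{\mathbf z}^{\forall\forall}=B_{\mathbf z}$ and $C_{\mathbf z}+Q_{\mathbf z}^{\forall\forall}=C_{\mathbf z}$;
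4. $B_{\mathbf z}+Q_{\mathbf z}^{\forall}=C_{\mathbf z}+Q_{\mathbf z}^{\forall}=D_{\mathbf z}$.

*Proof of Theorem 8.* Let $A=\{+,-,0,1\}$ and $E=\{+,-\}$. For $i\in\{0,1\}$, put
$$R_i(y_1,y_2,x)=(y_1,y_2\in E)\wedge(x=i\to y_1=y_2).$$
Zhuk [12, Section 3] proves that $\mathrm{QCSP}(\{R_0,R_1,\{+\},\{-\}\})$ is PSpace-hard. Let $\Gamma=\{R_0,R_1,N\}$, where $N=\{(+,-),(-,+)\}$.

The permutation $\pi$ that swaps $+$ and $-$ is an automorphism of $\Gamma$. We can therefore simulate the two constants by outermost existential variables $y_+,y_-$ with $N(y_+,y_-)$. The constraint $y=+$ becomes $N(y,y_-)$, and $y=-$ becomes $N(y,y_+)$. So $\mathrm{QCSP}(\Gamma)$ is PSpace-complete.

Define

$$
\varphi(a,b,c)=\begin{cases}a&\text{if }a\in E\text{ or }b=c,\\ +&\text{otherwise,}\end{cases}
\qquad
\psi(a,b)=\begin{cases}\pi(a)&\text{if }b\in E,\\ a&\text{otherwise.}\end{cases}
$$

On $E$, these operations act as the first argument and its image under $\pi$, respectively. Each returns $i\in\{0,1\}$ only if its first argument is $i$. Hence both are polymorphisms of $\Gamma$, and both are surjective.

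Suppose $\Gamma$ q-defines a mighty tuple II, and choose $\mathbf z$ with $B_{\mathbf z}\cap C_{\mathbf z}=\varnothing$. By conditions 2 and 3, $B$ and $C$ are contained in $D$ for every parameter. By conditions 1 and 4, there are $b\in B_{\mathbf z}$ and $c\in C_{\mathbf z}$ with $(b,c)\in Q_{\mathbf z}^{\beta}$ for a constant tuple $\beta$. Note that $b\ne c$.

Take any $\mathbf z'$ and suppose $e\in B_{\mathbf z'}\setminus E$. For any $\alpha$, apply $\varphi$ to the following three tuples of $Q$:
$$(\mathbf z',\alpha,e,e),\qquad(\mathbf z,\beta,b,c),\qquad(\mathbf z,\beta,b,b).$$
The result is $(\mathbf z',\alpha,e,+)$. By condition 3, $+\in B_{\mathbf z'}$. Thus $B_{\mathbf z'}$ meets $E$ for every $\mathbf z'$.

Choose $a\in B_{\mathbf z}\cap E$ and $a'\in B_{\mathbf 0}\cap E$, where $\mathbf 0=(0,\dots,0)$. Applying $\psi$ to $(\mathbf z,a)$ and $(\mathbf 0,a')$ gives $\pi(a)\in B_{\mathbf z}$. So $E\subseteq B_{\mathbf z}$. The same argument gives $E\subseteq C_{\mathbf z}$, a contradiction. ∎
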